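\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}\newtheorem{nota}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\QQ}{\mathcal Q}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\title{\textbf{Blow-up along arbitrary curves for $L^2$-critical Schr\"odinger equations and systems in the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Merle--Rapha\"el conjecture says that an $H^1$ solution of the $L^2$-critical Schr\"odinger equation which blows up in finite time concentrates at finitely many points and converges elsewhere. We prove that this description is false in the critical space $L^2(\R^2)$, and in $H^\sigma(\R^2)$ for every $\sigma<1/2$. For the cubic equation, and for every coupled cubic system that has a ground-state, we construct solutions of almost minimal mass whose collapsing core follows any prescribed continuous curve. The singular set can be any continuum, or the whole plane. It can also be empty, with the core reaching spatial infinity in finite time. We also obtain global solutions containing a soliton with no asymptotic velocity.
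\end{abstract}

\section{Introduction}
This paper concerns the system of $M\ge1$ coupled cubic Schr\"odinger equations in the plane,
\begin{equation}\tag{M-NLS}
i(v_i)_t+\Delta v_i+\sum_{j=1}^Mk_{ij}|v_j|^2v_i=0,\qquad i=1,\dots,M,\quad x\in\R^2,
\end{equation}
where $V=(v_1,\dots,v_M)$ takes values in $\mathbb C^M$ and the real couplings $k_{ij}=k_{ji}$ may have either sign. The simplest case is the focusing equation
\begin{equation}\tag{NLS}
\NN(u):=iu_t+\Delta u+|u|^2u=0,
\end{equation}
for which our results are already new. The scaling of these equations preserves the $L^2$ norm. The Cauchy problem is locally well-posed in $L^2$, and $H^\sigma$ regularity persists as long as the $L^2$ solution exists (\cite{CW}, \cite{Caz}).

Correia \cite{Cor} showed that the ground-states $\QQ$ of (M-NLS) govern the onset of blow-up, as they do for (NLS). An $H^1$ solution that blows up concentrates at least the mass of $\QQ$ around some point $X(t)$, and at minimal mass its profile is a ground-state. Such statements leave open what the point $X(t)$ does. For the scalar equation, Merle and Rapha\"el \cite{MR} conjectured that every $H^1$ solution with finite blow-up time $T$ satisfies
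\begin{equation}\label{MR}
|u(t)|^2\rightharpoonup\sum_{j=1}^Lm_j\delta_{\xi_j}+|u^*|^2,\qquad
u(t)\to u^*\ \text{ in $L^2$ away from }\xi_1,\dots,\xi_L,
\end{equation}
as $t\to T$, where each $m_j$ is at least the ground-state mass. They established this picture near the ground-state mass. It holds for the solutions built in \cite{Me}, \cite{BW}, \cite{Fan}, \cite{MaR} and \cite{RSZ}, and a proof for arbitrary $H^1$ data has recently been posted \cite{Dec}.

Statement \eqref{MR} involves only $L^2$ quantities, and much of the theory of (NLS) is known to survive at that regularity. This is so for mass concentration (\cite{Bo}, \cite{Ke}), for scattering below the ground-state \cite{Do} and for the exclusion of the self-similar rate \cite{KK}. The log-log regime persists under perturbations in $H^\sigma$, $\sigma>0$ (\cite{CR}, and \cite{MMSZ} in higher dimensions), and under random perturbations in $L^2$ \cite{FM}. As far as we know, the concentration points converge in every example constructed so far.

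We show that \eqref{MR} fails in $L^2$, even for solutions with a single core and with mass arbitrarily close to the minimal one. The point $X(t)$ can follow any continuous curve. The initial data, together with their Fourier transforms, lie in $H^\sigma$ for all $\sigma<1/2$. Among the examples is an analogue of the noncollision singularities of celestial mechanics \cite{Xia}: the core leaves every bounded set in finite time.

The mechanism is the following. A weak beam of very high frequency that crosses a soliton acts on it as a real potential. If the beam is switched on and off slowly, it changes the velocity and the rate of collapse of the soliton and, to every order, leaves its shape and its mass unchanged. To give a soliton of width $\lambda$ a velocity of order one, a beam of mass about $\lambda$ and frequency about $1/\lambda$ suffices, up to small powers of $\lambda$. The $H^\sigma$ norm of such a beam is about $\lambda^{1/2-\sigma}$. Infinitely many beams can therefore be placed in the initial data, each timed to meet the core at a later stage of the collapse.

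Several tools come from earlier work. Solving backwards from the singularity goes back to Merle \cite{Me}. From Bourgain and Wang \cite{BW} we take the idea of combining Weinstein's linear estimate \cite{We} with radiation that is flat at the blow-up point. The expansion of the beam is of the kind used in nonlinear geometric optics (\cite{DJMR}, \cite{CDS}).

Section 2 contains the definitions and the statements. Section 3 collects general lemmas on small solutions and on stability near a soliton. In section 4 we describe the deflection of a soliton by one beam, and in section 5 we prove the main theorem. Section 6 treats particular curves and discusses the exponent $1/2$. Section 7 gives the application to global solutions.

\section{Definitions and main results}

\begin{defi}
\begin{enumerate}
\item A solution on an interval $I$ is a function in $C(I,L^2)\cap L^4_{loc}(I,L^4)$ that satisfies the equation. It blows up at the finite time $T=\sup I$ if it cannot be continued past $T$.
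\item The singular set of such a solution $V$ consists of the points of $\R^2$ that have no neighbourhood on which $V(t)$ converges in $L^2$ as $t\to T$.
\item A bound-state is a nonzero $U\in(H^1)^M$ such that $e^{it}U$ solves (M-NLS). A ground-state is a bound-state of least action.
\item For $0\le\sigma\le1$, $\Sigma^\sigma$ is the space with norm $\|f\|_{H^\sigma}+\||x|^\sigma f\|_2$. For $\lambda>0$ and $X\in\R^2$, we write $f_{\lambda,X}(x)=\lambda^{-1}f((x-X)/\lambda)$.
\end{enumerate}
\end{defi}

We denote by $Q$ the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$.

\begin{nota}\label{red}
We always assume condition (P1) of \cite{Cor}, which is equivalent to the existence of ground-states. Here it reads
\begin{equation}\tag{P1}
k_*:=\max\Big\{\sum_{i,j}k_{ij}a_i^2a_j^2:\ a\in\R^M,\ |a|=1\Big\}>0.
\end{equation}
Fix a maximizer $a$. Since $\sum_jk_{ij}a_j^2a_i=k_*a_i$, the function $k_*^{-1/2}a\,u$ solves (M-NLS) whenever $u$ solves (NLS). Moreover
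\[
\QQ:=k_*^{-1/2}a\,Q
\]
is a ground-state. Indeed, a bound-state $U$ has zero energy, so its action is $\frac12\|U\|_2^2$, and the sharp scalar Gagliardo--Nirenberg inequality applied to $|U|$ gives $k_*\|U\|_2^2\ge\|Q\|_2^2$. It is therefore enough to carry out the constructions for (NLS).
\end{nota}

The linearization of (NLS) at $e^{is}Q(y)$ is $h_s=Ah$, where $A$ is the real-linear operator
\[
Ah=i(\Delta h-h+2Q^2h+Q^2\bar h).
\]
Let $\rho$ be the radial $H^1$ solution of $(-\Delta+1-3Q^2)\rho=|y|^2Q$. It satisfies $\int\rho Q=\frac12\|yQ\|_2^2\neq0$. Set
\[
\mathcal K=\operatorname{span}_\R\{iQ,\ Q+y\cdot\nabla Q,\ i|y|^2Q,\ \rho,\ \partial_1Q,\ \partial_2Q,\ iy_1Q,\ iy_2Q\}
\]
and $\mathcal K^c=\{h\in L^2:\im\int\bar hg=0\ \text{for all } g\in\mathcal K\}$. The elements of $\mathcal K$ and their derivatives are $O(e^{-3|y|/4})$. The next result is due to Weinstein \cite{We}, given the nondegeneracy of $Q$ proved by Kwong \cite{Kw}.

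\begin{lema}\label{wein}
One has $L^2=\mathcal K\oplus\mathcal K^c$, and the corresponding projections $\Pi$, $\Pi^c$ commute with $A$. The kernel of $A$ is spanned by $iQ$, $\partial_1Q$, $\partial_2Q$, and $A^4=0$ on $\mathcal K$. The operators $e^{sA}\Pi^c$ are bounded on $H^1$, uniformly in $s\in\R$.
\end{lema}

We note two consequences. By the Fredholm alternative, $A$ is an isomorphism of the space of Schwartz functions in $\mathcal K^c$. Also, $e^{sA}$ preserves the form $\im\int\bar fg$. Hence $e^{sA}\Pi^c$ is uniformly bounded on $H^{-1}$ by duality, and on $L^2$ by interpolation. This gives
\begin{equation}\label{lin}
\|e^{sA}f\|_2\le C\|f\|_2+C|s|^3\|e^{-|y|/2}f\|_1 .
\end{equation}

Our main results are the following. The blow-up time is normalized to be $0$.

\begin{teo}\label{main}
Assume (P1). Let $c:[0,\infty)\to\R^2$ be continuous and let $\delta>0$. There is a solution $V$ of (M-NLS) on $[-1,0)$, blowing up at $t=0$, with the following properties.
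\begin{enumerate}
\item $V(-1)\in\Sigma^\sigma$ for every $\sigma<1/2$, and $\|V(-1)\|_2\le\|\QQ\|_2+\delta$.
\item There are $V^*\in L^2$, parameters $\gamma(t)$, $\lambda(t)$, $X(t)$ and an increasing homeomorphism $\phi:[-1,0)\to[0,\infty)$ such that, as $t\to0$,
\begin{equation}\label{dec}
V(t)-e^{i\gamma(t)}\QQ_{\lambda(t),X(t)}\to V^*\ \text{ in }L^2,\qquad \lambda(t)=o(|t|),
\end{equation}
and
\[
X(t)-c(\phi(t))\to0.
\]
\item If $c$ is bounded, then $\sup_{-1\le t<0}\||x|^\sigma V(t)\|_2<\infty$ for every $\sigma<1/2$.
\end{enumerate}
\end{teo}

\begin{teo}\label{sets}
Assume (P1). Let $K$ be a nonempty compact connected subset of the sphere $\R^2\cup\{\infty\}$. Then $K\cap\R^2$ is the singular set of one of the solutions in theorem \ref{main}. In particular, the singular set may be any continuum in the plane, the whole plane, or the empty set.
\end{teo}

\begin{nota}
Proposition \ref{sharp} shows that properties 1 and 3 cannot both hold for some $\sigma>1/2$ unless $X(t)$ converges. We do not know whether \eqref{MR} holds for all $H^\sigma$ data when $1/2\le\sigma<1$. Our proof is restricted to the plane: it uses a polynomial nonlinearity and a direction transverse to the beam.
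\end{nota}

\section{General lemmas}
We use the functionals
\[
E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac14\|u\|_4^4,\qquad P(u)=\im\int\bar u\nabla u,\qquad D(u)=\im\int\bar u\,x\cdot\nabla u .
\]
Along solutions in $\Sigma^1$, $E$ and $P$ are constant, $\frac d{dt}\|xu\|_2^2=4D$ and $\frac d{dt}D=4E$. We also use without comment that, near a given solution on a compact time interval, the flow is defined and Lipschitz in $L^2$.

A \emph{frame} consists of affine functions $\lambda(t)>0$ and $X(t)\in\R^2$, a constant $\gamma$, and a primitive $s(t)$ of $\lambda^{-2}$. It maps a function $v(s,y)$ to
\[
u(t,x)=\frac1\lambda\,v\Big(s,\frac{x-X}\lambda\Big)\exp i\Big(\gamma+\frac{|\dot X|^2t}4+\frac{\dot X\cdot(x-X)}2+\frac{\dot\lambda|x-X|^2}{4\lambda}\Big).
\]
By the Galilean and pseudo-conformal symmetries, it sends solutions to solutions. It preserves the $L^\infty L^2$ and $L^2L^\infty$ norms of $v$ and the $L^1L^2$ norm of $\NN(v)$.

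The image of $e^{is}Q$ is called a \emph{bubble} with parameters $(\lambda,X)$. The image of a bubble with parameters $(\mu(s),Y(s))$ is again a bubble. Its parameters $(\lambda',X')$ are given by
\begin{equation}\label{comp}
\lambda'=\lambda\mu,\quad X'=X+\lambda Y,\quad \dot\lambda'=\dot\lambda\mu+\frac{\mu_s}\lambda,\quad \dot X'=\dot X+\dot\lambda Y+\frac{Y_s}\lambda .
\end{equation}

\begin{lema}\label{small}
There is $\eta_1\in(0,1)$ such that a solution $z$ of (NLS) with $z(0)\in C_c^\infty$ and $\|z(0)\|_2\le\eta_1$ is global and has the following properties.
\begin{enumerate}
\item[(a)] $\|\partial_e^kz(t)\|_2\le C_k\|\partial_e^kz(0)\|_2$ for every direction $e$ and all $k$, $t$.
\item[(b)] $\|z\|_{L^2(I,L^\infty)}\le C|I|^{1/10}\|z(0)\|_{H^{1/4}}$ for every interval $I$.
\item[(c)] If $0\in I$, $\tilde z\in C(I,H^2)$ and $\|\tilde z(0)\|_2+\|\NN(\tilde z)\|_{L^1(I,L^2)}\le\eta_1$, then
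\[
\|z-\tilde z\|_{L^\infty(I,L^2)}\le C\|z(0)-\tilde z(0)\|_2+C\|\NN(\tilde z)\|_{L^1(I,L^2)}.
\]
\item[(d)] Let $d(x)=\dist(x,\supp z(0))$. For $n\ge1$ and $R\ge R_0>0$,
\[
\|z(t)\|_{L^2(d\ge R)}\le C_{n,R_0}\,(1+\|z(0)\|_{H^{2n}})\,(|t|/R)^n .
\]
\end{enumerate}
\end{lema}
\begin{proof}
Parts (a)--(c) belong to the standard small data theory \cite{Caz}. For (a), use $\|\partial_e^k(|z|^2z)\|_{4/3}\le C_k\|z\|_4^2\|\partial_e^kz\|_4$. For (b), use the Strichartz bound in $L^{5/2}W^{1/4,10}$ and the embedding $W^{1/4,10}\subset L^\infty$.

For (d) we may assume $|t|\le R$. Put $k=2n$, $h=R/2k$ and $F(r)=\sup_{|t'|\le|t|}\|z(t')\|_{L^2(d\ge r)}$. Every real cutoff $\varphi$ satisfies $|\frac d{dt}\|\varphi z\|_2|\le2\|\nabla\varphi\cdot\nabla z\|_2$. Take $\varphi=0$ on $\{d\le r+h\}$ and $\varphi=1$ on $\{d\ge r+2h\}$. Estimate $\nabla z$ on $\{d\ge r+h\}$ by interpolating between $L^2$ and $H^k$, after multiplying $z$ by a cutoff supported in $\{d\ge r\}$. With (a), this gives
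\[
F(r+2h)\le C(1+\|z(0)\|_{H^k})^{1/k}\,\frac{|t|}R\,F(r)^{1-1/k}.
\]
Iterate $k$ times, starting from $F(0)\le1$, and note that $k/2\le\sum_{j=0}^{k-1}(1-1/k)^j\le k$.
\end{proof}

The next lemma says that, backwards in time, errors near a soliton grow at most polynomially, even in the presence of distant radiation.

\begin{lema}\label{stab}
There are $\eta_0,C>0$ with the following property. Let $1\le s_0<s_1\le\infty$, and let $\tilde v=e^{is}Q+w$ be continuous with values in $L^2$ between $s_0$ and $s_1$. Set
\[
\omega(s)=\|e^{-|y|/2}w(s)\|_2,\qquad \mathcal E(s)=\int_s^{s_1}r^3\|\NN(\tilde v)(r)\|_2\,dr,
\]
and suppose that $\|w\|_{L^2L^\infty}\le\eta_0$ and $\omega(s)+\mathcal E(s)\le\eta_0s^{-9}$ for all $s$.
\begin{enumerate}
\item[(a)] If $s_1<\infty$, every solution with $\|v(s_1)-\tilde v(s_1)\|_2\le\eta_0s_1^{-8}$ exists on $[s_0,s_1]$ and satisfies
\[
\|v(s)-\tilde v(s)\|_2\le Cs_1^3\|v(s_1)-\tilde v(s_1)\|_2+C\mathcal E(s).
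\]
Two such solutions satisfy $\|v(s)-v'(s)\|_2\le Cs_1^3\|v(s_1)-v'(s_1)\|_2$.
\item[(b)] If $s_1=\infty$, the solutions $v_r$ with $v_r(r)=\tilde v(r)$ converge in $L^2$ as $r\to\infty$, locally uniformly in time. The limit is a solution with $\|v(s)-\tilde v(s)\|_2\le C\mathcal E(s)$.
\end{enumerate}
\end{lema}
\begin{proof}
(a) The function $h=e^{-is}(v-\tilde v)$ solves $h_s=Ah+f$, with
\[
|f|\le C\big(Q|w|+|w|^2+Q|h|+|h|^2\big)|h|+|\NN(\tilde v)|.
\]
Let $J_r=[r,r+1]\cap[s_0,s_1]$ and $H(s)=\sup_{s\le r\le s_1}(\|h(r)\|_2+\|h\|_{L^3(J_r,L^6)})$. On $[s,s_1]$ we have $\|w^2h\|_{L^1L^2}\le\eta_0^2H(s)$. On each $J_r$, H\"older's inequality and the bound $\|Qw\|_3\le C\omega^{2/3}\|w\|_\infty^{1/3}$ give
\begin{gather*}
\|Qwh\|_{L^1L^2}\le C\eta_0r^{-10/3}H(r),\qquad
\|e^{-|y|/2}(Q|w|+|w|^2)h\|_{L^1L^1}\le C\eta_0r^{-5}H(r),\\
\|Qh^2\|_{L^1L^2}+\|h^3\|_{L^1L^2}\le C\big(H(r)^2+H(r)^3\big).
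\end{gather*}
Apply Duhamel's formula from $s_1$ with \eqref{lin}, and then the free Strichartz estimate on each $J_r$. As long as $H(r)\le\sqrt{\eta_0}\,r^{-5}$ on $[s,s_1]$, summing over $r=s,s+1,\dots$ yields
\[
H(s)\le Cs_1^3\|h(s_1)\|_2+C\mathcal E(s)+C\sqrt{\eta_0}\,H(s).
\]
For small $\eta_0$ the last term is absorbed, and $H(s)\le C\eta_0s^{-5}$. A continuity argument gives existence on $[s_0,s_1]$ and the first estimate.

The difference $h-h'$ solves the same kind of equation, with source bounded by
\[
C\big(Q|w|+|w|^2+Q|h|+Q|h'|+|h|^2+|h'|^2\big)|h-h'|.
\]
The same computation gives the second estimate.

(b) For $r'>r$ large, (a) gives $\|v_{r'}(r)-\tilde v(r)\|_2\le C\eta_0r^{-9}\le\eta_0r^{-8}$. Hence $\|v_{r'}-v_r\|_2\le Cr^{-5}$ on $[s_0,r]$.
\end{proof}

We shall apply the lemma in the frames of various bubbles. If $w$ is itself a solution, then
\begin{equation}\label{err}
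\|\NN(e^{is}Q+w)\|_2\le C\omega\,(1+\|w\|_\infty).
\end{equation}

A pair $(B,Z)$ is called \emph{admissible} if $B$ is a bubble with $\lambda(t)=\ell|t|$, $\ell>0$, and $Z$ is a solution such that $Z(0)\in C_c^\infty$, $\|Z(0)\|_2<\eta_1$ and $Z(0)$ vanishes near the blow-up point $X(0)$ of $B$. The next lemma is a version of the theorem of Bourgain and Wang.

\begin{lema}\label{bw}
For each admissible pair there is a unique solution $u=u[B,Z]$, defined for small $t<0$, such that $\|u(t)-B(t)-Z(t)\|_2=O(|t|^n)$ for all $n$. Suppose that it extends to $[-1,0)$ and that $\|u(-1)-f\|_2\le\eta_2$, where $f\in H^1$ and $\eta_2$ is a small absolute constant. Then
\begin{equation}\label{theta}
\|u(-1)\|_{\Sigma^1}+\sup_{-1\le t<0}\|xu(t)\|_2\le C_f\Theta,\qquad \Theta=1+\ell+|X(0)|+|\dot X|+\|Z(0)\|_{\Sigma^1}.
\end{equation}
In particular, $u(-1)\in\Sigma^1$ whenever $u$ extends to $[-1,0)$.
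\end{lema}
\begin{proof}
Use the frame of $B$, with $s=1/(\ell^2|t|)$. By lemma \ref{small}(d), $\omega=O(|t|^n)$ for all $n$. By lemma \ref{small}(b) and \eqref{err}, lemma \ref{stab} applies on some interval $[t_*,0)$. Part (b) gives existence, and part (a) with $s_1\to\infty$ gives uniqueness.

The solution $u$ is the limit, as $r\to0^-$, of the solutions with $u_r(r)=B(r)+Z(r)$. Consider the energy, the functional $D$ and the variance of $B(r)+Z(r)$. After the derivatives are moved onto $B$, all cross terms are $O(|r|^{-2}\omega)$, so they tend to $0$. The other terms add up to $O(\Theta^2)$, since $\|xB(t)\|_2^2=|X(t)|^2\|Q\|_2^2+\lambda(t)^2\|yQ\|_2^2$ determines $E(B)$ and $D(B)$. Thus, for $r$ near $0$,
\[
|E(u_r)|+\sup_{-1\le t\le r}\|xu_r(t)\|_2^2\le C\Theta^2.
\]
The Gagliardo--Nirenberg inequality applied to $u_r(-1)-f$ gives $E(u_r)\ge\frac18\|\nabla u_r(-1)\|_2^2-C_f$. Now let $r\to0$.
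\end{proof}

\section{Deflection of a soliton by a beam}
In this section $m\ge10$ is an integer, $(\alpha,\beta)$ ranges over a bounded subset of $\R^2$, and $\e>0$ is small. Constants do not depend on $\e$, $\alpha$ or $\beta$. We put $s_\pm=\pm3/\e$ and $J=[s_-,s_+]$.

\begin{prop}\label{kick}
There are a smooth function $\tilde v$ on $J\times\R^2$, a bubble $B_-$ with parameters $(\mu(s),Y(s))$, and functions $\zeta_\pm\in C_c^\infty$ supported in $\{|y|\le3\e^{-2}\}$, with the following properties for every $k$.
\begin{enumerate}
\item[(a)] On $J$,
\[
\|\NN(\tilde v)\|_2\le C\e^{20m},\quad\|\tilde v-e^{is}Q\|_\infty\le C\e^m,\quad\|\langle\e^2y\rangle^k(\tilde v-e^{is}Q)\|_2\le C_k\e^{m-1}.
\]
\item[(b)] $\|\zeta_\pm\|_{H^k}\le C_k\e^{m-1}$ and, with $B_+=e^{is}Q$,
\[
\tilde v(s_\pm,y)=B_\pm(s_\pm,y)+e^{iy_1/\e}\zeta_\pm(y_1\mp6\e^{-2},y_2)+O_{L^2}(\e^{20m}).
\]
\item[(c)] $|\mu(s_-)-1|+|Y(s_-)|\le C\e^{2m-4}$, and
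\[
Y_s=\e^{2m-1}(0,\alpha)+O(\e^{2m}),\qquad\mu_s=\e^{2m-1}\beta+O(\e^{2m}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1: the profile of the beam.} Let $q(r)=\int Q(y_1,r)^2dy_1$. We choose a real function $g$, in a bounded subset of $C_c^\infty(\R)$, such that
\begin{equation}\label{g}
4\int g^2q'=\alpha\|Q\|_2^2,\qquad4\int g^2(rq)'=\beta\|yQ\|_2^2 .
\end{equation}
To see that this is possible, note that $q'$ is odd and negative on $(0,\infty)$, while $(rq)'$ is even and takes both signs on $(0,\infty)$. So there are four bumps $g_j$ with disjoint supports for which the vectors $\int g_j^2\,(q',(rq)')$ lie in the four open quadrants. The nonnegative combinations of these vectors fill $\R^2$, and we take for $g$ a linear combination of the $g_j$. We also fix a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$.

\smallskip
\textit{Step 2: the ansatz.} We look for a finite sum
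\[
\tilde v=e^{is}\sum_{l\in\mathbb Z}v_l(s,y)e^{il\theta},\qquad\theta=y_1/\e-s/\e^2.
\]
Then $\NN(\tilde v)=e^{is}\sum_lR_le^{il\theta}$, where
\[
R_l=i\partial_sv_l+\frac{l-l^2}{\e^2}v_l+\frac{2il}\e\partial_1v_l+\Delta v_l-v_l+\sum_{l_1-l_2+l_3=l}v_{l_1}\bar v_{l_2}v_{l_3}.
\]
The beam will occupy the set $\Gamma=\{(s,y)\in J\times\R^2:|s-\e y_1/2|\le1/\e\}$, on which $|y_1|\le8\e^{-2}$.

Let $\partial$ stand for any product of the operators $\e^{-1}\partial_s$, $\partial_1$, $\partial_2$. We use three classes of $\e$-dependent smooth functions on $J\times\R^2$. In each, the bound is required for every $k$ and $\partial$, uniformly in $\e$.
\begin{itemize}
\item $f\in\Sc$ if $\langle y\rangle^k\partial f$ is bounded.
\item $f\in\Sc_\Gamma$ if $f\in\Sc$ and $\supp f\subset\Gamma$.
\item $f\in\W$ if $\supp f\subset\Gamma$ and $\sup_{s,y_1}\|\langle\e y_2\rangle^k\partial f\|_{L^2(dy_2)}$ is bounded.
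\end{itemize}
Then $\Sc_\Gamma\subset\W$, $\W\cdot\W\subset\W$ and $\Sc\cdot\W\subset\Sc_\Gamma$. On the intervals $J_\pm=\{2/\e\le\pm s\le3/\e\}$, the set $\Gamma$ lies in $\{|y_1|\ge2\e^{-2}\}$. Hence
\begin{equation}\label{gone}
\Sc_\Gamma\subset\e^k\Sc\ \text{ on }J_\pm,\text{ for every }k.
\end{equation}

\smallskip
\textit{Step 3: two linear problems.} Let $\mathcal L=i\partial_s+2i\e^{-1}\partial_1+\partial_2^2-1$. We claim that for $f\in\Sc_\Gamma+\e^2\W$ there is $h$ with
\begin{equation}\label{L1}
\mathcal Lh=f,\qquad h\in\e\W,\qquad\partial_1^2h\in\e(\Sc_\Gamma+\e^2\W).
\end{equation}
Take $h=0$ off $\Gamma$ and, on $\Gamma$,
\[
h(s,y_1,\cdot)=\frac\e{2i}\int_0^{y_1}e^{\frac{i\e}2(y_1-r)(\partial_2^2-1)}f\big(s-\tfrac\e2(y_1-r),r,\cdot\big)\,dr .
\]
The path of integration stays in $\Gamma$, the function $h$ is smooth, and $\mathcal Lh=f$. The formula commutes with $\partial_s$ and $\partial_2$. For $|t|\le4/\e$, conjugation by $e^{it\partial_2^2}$ changes $\e y_2$ by a bounded multiple of $\partial_2$. The weighted $L^2(dy_2)$ norms of $f$ and its derivatives have bounded integrals over $|r|\le8\e^{-2}$. This proves the bounds on $h$ that involve no $\partial_1$. The others follow by induction from
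\[
\partial_1h=\frac\e{2i}\big(f-(i\partial_s+\partial_2^2-1)h\big).
\]
This identity also gives $\partial_1h\in\e\Sc_\Gamma+\e^2\W$. Differentiating it in $y_1$ gives the last claim in \eqref{L1}.

In the same way, the function
\[
b=\chi(\e s-\e^2y_1/2)\,e^{\frac{i\e}2y_1(\partial_2^2-1)}g
\]
satisfies $\mathcal Lb=0$, $b\in\W$, $\partial_1b\in\e\W$ and $\partial_1^2b\in\e^2\W$.

Next, for $f\in\Sc$, put $h=-A^{-1}\Pi^cf+\int_{s_+}^se^{(s-r)A}\Pi f(r)\,dr$. Since $A^4\Pi=0$, the integral is a sum of primitives of order at most four, and each integration costs a factor $\e^{-1}$. Therefore
\begin{equation}\label{L0}
h\in\e^{-4}\Sc,\qquad\partial_sh-Ah-f=-A^{-1}\Pi^c\partial_sf\in\e\Sc,\qquad\Pi h(s_+)=0 .
\end{equation}

\smallskip
\textit{Step 4: solution to high order.} We show that for each $j\ge m$ there is a finite family $(v_l)$ with $\Pi(v_0(s_+)-Q)=0$ and
\begin{gather}
v_0\in Q+\e^{2m-4}\Sc,\qquad v_1\in\e^mb+\e^{m+1}\W,\qquad v_l\in\e^{m+2}\Sc_\Gamma\quad(l\ne0,1),\label{size}\\
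R_0\in\e^{j+m}\Sc,\qquad R_1\in\e^j(\Sc_\Gamma+\e^2\W),\qquad R_l\in\e^j\Sc_\Gamma\quad(l\ne0,1).\label{res}
\end{gather}
For $j=m$, take $v_0=Q$, $v_1=\e^mb$ and the other $v_l$ equal to zero.

To pass from $j$ to $j+1$, add to each $v_l$ a correction $h_l$:
\begin{itemize}
\item $h_0\in\e^{j+m-4}\Sc$ is given by \eqref{L0} with $f=iR_0$;
\item $h_1\in\e^{j+1}\W$ is given by \eqref{L1} with $f=-R_1$;
\item $h_l=\e^2R_l/(l^2-l)\in\e^{j+2}\Sc_\Gamma$ for $l\neq0,1$.
\end{itemize}
The old residuals, the new linear terms and the term $2Q^2h_0+Q^2\bar h_0$ together satisfy \eqref{res} with $j+1$ in place of $j$. Each remaining term is cubic and contains a correction.

If all three indices of such a term equal $1$, then $l=1$ and the term lies in $\e^{j+1+2m}\W$. Otherwise one factor belongs to $\Sc$. If $l\ne0$, some factor is also supported in $\Gamma$, so the term lies in $\e^{j+1}\Sc_\Gamma$. If $l=0$, either all indices vanish or at least two are nonzero. In the first case the term lies in $\e^{j+3m-8}\Sc$, and in the second it lies in $\e^{j+1+m}\Sc_\Gamma$. This completes the induction.

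Fix $j=20m+4$. Elements of $\W$ have $L^2(\R^2)$ norm $O(\e^{-1})$, so (a) holds.

\smallskip
\textit{Step 5: before and after the passage of the beam.} By \eqref{gone},
\begin{equation}\label{slow}
i\partial_sv_0+\Delta v_0-v_0+|v_0|^2v_0\in\e^j\Sc\quad\text{on }J_\pm.
\end{equation}
Let $e^{is}U$ be an exact solution with $U\in Q+\e^5\Sc$ on $J_\pm$, and let $d=v_0-U$. We claim that $d\in\e^{j-4}\Sc$ on $J_\pm$ under either of the conditions
\[
\text{(A)}\ \ \Pi d(s_\pm)=0;\qquad\text{(B)}\ \ \Pi d(s_\pm)\in\R\rho\ \text{ and }\ \|v_0(s_\pm)\|_2^2=\|U\|_2^2+O(\e^j).
\]
Suppose $d\in\e^k\Sc$ with $5\le k\le j-5$. Then $f:=\partial_sd-Ad\in\e^{k+5}\Sc$ by \eqref{slow}, and so
\[
\Pi^cd=A^{-1}\Pi^c(\partial_sd-f)\in\e^{k+1}\Sc.
\]
Under (B), the mass condition gives $\operatorname{Re}\int Q\,d(s_\pm)=O(\e^{k+5})$. This linear form vanishes on $\mathcal K^c$ and does not vanish on $\rho$. Thus $\Pi d(s_\pm)=O(\e^{k+5})$ in both cases, and Duhamel's formula on $\mathcal K$ gives $\Pi d\in\e^{k+1}\Sc$. The claim follows by induction on $k$.

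On $J_+$, condition (A) holds with $U=Q$. Hence $v_0\in Q+\e^{j-4}\Sc$ there, and $\|v_0(s_+)\|_2^2-\|Q\|_2^2=\|d(s_+)\|_2^2=O(\e^j)$.

We carry this information across $J$ with the identity
\begin{equation}\label{cons}
\frac d{ds}\sum_l(1-l)\|v_l\|_2^2=2\sum_l(1-l)\im\int\bar v_lR_l .
\end{equation}
To check it, note that the quartic contribution is the imaginary part of the sum of $(1-l)\int\bar v_lv_{l_1}\bar v_{l_2}v_{l_3}$ over $l+l_2=l_1+l_3$. By symmetry, the weight may be replaced by $1-(l+l_2)/2$. Exchanging the pairs $(l,l_2)$ and $(l_1,l_3)$ then shows that the sum is real.

The right side of \eqref{cons} has integral $O(\e^j)$ over any subinterval of $J$, and $v_1$ does not appear on the left. With \eqref{size} and \eqref{gone}, we obtain
\begin{equation}\label{mass}
\|v_0\|_2^2=\|Q\|_2^2+O(\e^{2m+4})\ \text{ on }J,\qquad\|v_0(s_-)\|_2^2=\|Q\|_2^2+O(\e^j).
\end{equation}

The values of all bubbles at a fixed time form a seven-parameter family through $Q$. Its tangent space at $Q$ is a complement of $\R\rho$ in $\mathcal K$. By the inverse function theorem, there is a bubble $B_-=e^{is}U$ with $\Pi(v_0-U)(s_-)\in\R\rho$, and the parameters of $U(s_-)$ are within $O(\e^{2m-4})$ of those of $Q$. The explicit formula for a bubble shows that $U\in Q+\e^{2m-6}\Sc$ on $J_-$. By \eqref{mass}, condition (B) holds. Therefore
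\begin{equation}\label{ends}
e^{is_\pm}v_0(s_\pm)=B_\pm(s_\pm)+O(\e^{20m})\quad\text{in the Schwartz space}.
\end{equation}
The function $v_1(s_\pm)$ is supported in $\{|y_1\mp6\e^{-2}|\le2\e^{-2}\}$. Cutting it off smoothly to $\{|y_2|\le\e^{-2}\}$ costs less than any power of $\e$. Up to a translation and a constant phase, this defines $\zeta_\pm$, and (b) follows.

\smallskip
\textit{Step 6: the force.} By \eqref{size}, \eqref{res} and $\partial_1b\in\e\W$, we have on $J$
\[
i\partial_sv_0+\Delta v_0-v_0+|v_0|^2v_0+\Phi v_0\in\e^{2m+1}\Sc,\qquad\Phi=2\e^{2m}\chi(\e s)^2g(y_2)^2.
\]
The function $Q$ is a critical point of $E+\frac12\|\cdot\|_2^2$, and $E(Q)=0$. So \eqref{size} and \eqref{mass} give $E(v_0)=O(\e^{2m+4})$. The momentum and virial identities then read
\[
\frac d{ds}P(v_0)=\int Q^2\nabla\Phi+O(\e^{2m+1}),\qquad\frac d{ds}D(v_0)=\int Q^2\,y\cdot\nabla\Phi+O(\e^{2m+1}).
\]
Integrate over $J$, and use \eqref{ends} and \eqref{g}. At $s=s_-$ we get
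\[
P(B_-)=\tfrac12\e^{2m-1}\|Q\|_2^2\,(0,\alpha)+O(\e^{2m}),\qquad D(B_-)=\tfrac12\e^{2m-1}\|yQ\|_2^2\,\beta+O(\e^{2m}).
\]
Since $P(B_-)=\frac12\|Q\|_2^2Y_s$ and $D(B_-)=\frac12\|yQ\|_2^2\mu\mu_s+\frac12\|Q\|_2^2\,Y\cdot Y_s$, this proves (c).
\end{proof}

\section{Proof of the main result}
We first show that the blow-up point of $u[B,Z]$ can be moved anywhere by a perturbation that is small in $\Sigma^\sigma$. Fix $\sigma<1/2$ and an admissible pair $(B,Z)$ such that $u=u[B,Z]$ is defined on $[-1,0)$. The parameters of $B$ are $(\ell|t|,X(t))$, and $\xi_0=X(0)$.

The small parameter is now $\tau$. Constants may depend on all the fixed objects, but not on $\tau$. A quantity is \emph{negligible} if it is $O(\tau^n)$ for every $n$.

The first lemma removes the existing radiation from a line.

\begin{lema}\label{clear}
Let $L$ be a line through $\xi_0$. For small $\tau$ there are admissible pairs $(B,Z_\tau)$ with $\supp Z_\tau(0)\subset\supp Z(0)\setminus L$, such that $u_\tau=u[B,Z_\tau]$ is defined on $[-1,0)$ and, as $\tau\to0$,
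\[
\|Z_\tau(0)-Z(0)\|_2+\|u_\tau(-1)-u(-1)\|_{\Sigma^\sigma}+\sup_{-1\le t<0}\|\langle x\rangle^\sigma(u_\tau-u)(t)\|_2\to0 .
\]
\end{lema}
\begin{proof}
Choose coordinates with $\xi_0=0$ and $L=\{x_2=0\}$, and let $Z(0)$ vanish for $|x|\le3r$. Set $Z_\tau(0)=(1-\psi(x_2/\tau))Z(0)$, where $\psi\in C_c^\infty(\R,[0,1])$ equals $1$ near $0$. Let $\zeta=Z_\tau-Z$. Then $\zeta(0)$ vanishes for $|x_1|\le2r$, and by lemma \ref{small}
\[
\|\zeta(t)\|_2\le C\tau^{1/2},\quad\|Z_\tau(0)\|_{\Sigma^1}\le C\tau^{-1/2},\quad\|Z_\tau(0)\|_{H^{1/4}}\le C,\quad\|\partial_1^k\zeta(t)\|_2\le C_k .
\]
For a cutoff $\varphi(x_1)$ we have
\[
\Big|\frac d{dt}\|\varphi\zeta\|_2\Big|\le2\|\varphi'\partial_1\zeta\|_2+C\big(\|Z\|_\infty^2+\|Z_\tau\|_\infty^2\big)\|\varphi\zeta\|_2 .
\]
Gronwall's inequality and lemma \ref{small}(b) dispose of the last term. The iteration in the proof of lemma \ref{small}(d), carried out in the variable $x_1$ alone, then gives $\|\zeta(t)\|_{L^2(|x_1|\le r)}\le C_n|t|^n$, uniformly in $\tau$. So lemma \ref{stab}(b) applies to $B+Z_\tau$ on an interval $[t_*,0)$ independent of $\tau$, and $\|u_\tau-B-Z_\tau\|_2\le C_n|t|^n$ there.

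Let $0<\kappa<1/16$. For $|t|\le\tau^\kappa$ we have obtained $\|u_\tau-u\|_2\le C\tau^{1/2}$. Apply lemma \ref{stab}(a) to $B+Z$ on $[t_*,-\tau^\kappa]$, and the Lipschitz property of the flow on $[-1,t_*]$. This shows that $u_\tau$ exists on $[-1,0)$, with $\sup_t\|u_\tau-u\|_2\le C\tau^{1/2-3\kappa}$. Interpolation with \eqref{theta} bounds the last two norms in the statement by $C\tau^{(1/2-3\kappa)(1-\sigma)-\sigma/2}$. The exponent is positive if $\kappa$ is small.
\end{proof}

\begin{prop}\label{move}
Let $\xi_1\ne\xi_0$. Suppose that $\supp Z(0)$ meets neither the segment $S=[\xi_0,\xi_1]$ nor the line $L$ perpendicular to $S$ at $\xi_0$. For small $\tau$ there are admissible pairs $(B_\tau,Z_\tau)$, with blow-up point $\xi_1$ and scale $\ell_\tau|t|$, such that $u_\tau=u[B_\tau,Z_\tau]$ is defined on $[-1,0)$ and the following hold.
\begin{enumerate}
\item[(a)] As $\tau\to0$, $\ \ell_\tau+\|Z_\tau(0)-Z(0)\|_2+\|u_\tau(-1)-u(-1)\|_{\Sigma^\sigma}\to0$.
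\item[(b)] As $\tau\to0$, $\ \sup_{-1\le t<0}\|\langle x\rangle^\sigma(u_\tau-u)(t)\|_{L^2(\Omega)}\to0$, where $\Omega=\{x:\dist(x,S)\ge1\}$.
\item[(c)] Given $\eta>0$, there is $t_1<0$ such that, for all small $\tau$ and each $t\in[t_1,0)$, one can find $\gamma$, $\lambda$, $\xi$ with
\[
\|u_\tau(t)-Z(0)-e^{i\gamma}Q_{\lambda,\xi}\|_2\le\eta,\qquad0<\lambda\le2\ell|t|,\qquad\dist(\xi,S)\le\eta .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The new solution will stay close to $u$ until shortly before time $-\tau$. A beam then sends its core from $\xi_0$ to $\xi_1$.

\smallskip
\textit{Step 1: the two bubbles.} Fix $m\ge10$ with $2m(1-2\sigma)>5$, and set
\[
\e=\tau^2,\qquad\lambda_0=\tau\e^{2m-1}=\tau^{4m-1}.
\]
Let $B_\tau$ be a bubble with parameters
\[
\lambda_\tau(t)=\lambda_0|t|/\tau,\qquad X_\tau(t)=\xi_1+(\xi_1-\xi_0)t/\tau .
\]
Its constant phase will be chosen below. In its frame we use the time $s=(t+\tau)/(\lambda_0\lambda_\tau(t))$. The values $s_\pm=\pm3/\e$ correspond to times $t_\pm=-\tau+O(\lambda_0^2/\e)$.

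Choose the orthonormal basis $e_1,e_2$ for the variable $y$, and numbers $\alpha$, $\beta$, so that
\[
\alpha e_2=\tau\dot X-(\xi_1-\xi_0),\qquad\beta=-\tau\ell .
\]
The angle between $e_1$ and $L$ tends to $0$. Apply proposition \ref{kick}, and let $\tilde u$ and $B'$ be the images of $\tilde v$ and $B_-$ under the frame of $B_\tau$. Since $\e^{2m}=\tau\lambda_0$, formula \eqref{comp} shows that the parameters of $B'$ satisfy
\begin{equation}\label{Bp}
\dot\lambda'=-\ell+O(\tau),\quad\dot X'=\dot X+O(\tau),\quad\lambda'(t_-)=\lambda_0(1+o(1)),\quad X'(t_-)=\xi_0+O(\lambda_0).
\end{equation}
So they converge to the parameters of $B$. We choose the constant phase of the frame so that $B'(-1)$ and $B(-1)$ have the same phase at their centres. Then $B'(t)\to B(t)$ in $L^2$ for each $t<0$.

\smallskip
\textit{Step 2: the beams.} Let $z_\pm$ be the solution whose value at $t_\pm$ is the image of the term containing $\zeta_\pm$ in proposition \ref{kick}(b). We use $z_-$ on $I_-=[-2\tau,t_-]$ and $z_+$ on $I_+=[t_+,0]$. With the velocity $\nu=2e_1/(\e\lambda_0)$, we can write
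\[
z_\pm(t_\pm,x)=\frac{e^{i\nu\cdot x/2}}{\lambda_0}\,f_\pm\Big(\frac{x-\xi_0-(t_\pm+\tau)\nu}{\lambda_0}\Big),
\]
where $f_\pm$ is supported in $\{|y|\le4\e^{-2}\}$ and $\|f_\pm\|_{H^k}\le C_k\e^{m-1}$. Since $|\nu|=2\tau^{-4m-1}$, lemma \ref{small}(a) gives
\begin{equation}\label{zk}
\|z_\pm(t)\|_{H^k}\le C_k\tau^{2m-2-(4m+1)k}\qquad(k\ge0).
\end{equation}
In particular $z_\pm\to0$ in $H^{1/4}$.

Apply lemma \ref{small}(d) to the solution with datum $f_\pm$, and undo the scaling and the Galilean transformation. Uniformly for $t\in I_\pm$, the function $z_\pm(t)$ is negligible in $L^2$ outside the disc
\[
\mathcal D(t)=\big\{x:\ |x-\xi_0-(t+\tau)\nu|\le4\e^{-2}\lambda_0+\e^{1/2}R(t)\big\},\qquad R(t)=|t+\tau||\nu| .
\]
On $I_\pm$ we have $R(t)\ge(6-o(1))\e^{-2}\lambda_0$, so $\mathcal D(t)$ is at distance at least $R(t)/4$ from $\xi_0$. For $B_\tau$ on $I_+$, and for $B'$ on $I_-$, both the scale and the distance from the centre to $\xi_0$ are $O(\e R(t))$. Hence the contribution of $z_\pm$ to the quantity $\omega$ of lemma \ref{stab} is negligible in these two frames.

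By lemma \ref{small}(d), for $|t|\le2\tau$ the function $Z(t)$ is negligible in $L^2$ within a fixed distance of $S\cup L$. So its contribution to $\omega$ is negligible too. It is also negligible outside any fixed neighbourhood of the compact set $\supp Z(0)$. A small such neighbourhood misses every disc $\mathcal D(t)$, because the points of $\mathcal D(t)$ satisfy $\dist(x,L)\le o(1)(1+|x|)$. With lemma \ref{small}(b), it follows that
\begin{equation}\label{cross}
\|\NN(Z+z_\pm)\|_{L^1(I_\pm,L^2)}\ \text{ is negligible}.
\end{equation}

Define $Z_\tau(0)=Z(0)+\varphi z_+(0)$, where $\varphi$ is a standard cutoff equal to $1$ on $\mathcal D(0)$ and supported in the concentric disc of twice the radius. The distance from that disc to $S$ tends to infinity, so $(B_\tau,Z_\tau)$ is admissible. By \eqref{zk},
\begin{equation}\label{Zt}
\|Z_\tau(0)-Z(0)\|_{H^{1/4}}\to0,\qquad\|Z_\tau(0)\|_{\Sigma^1}\le C\tau^{-2m-3}.
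\end{equation}
By \eqref{cross} and lemma \ref{small}(c), $Z_\tau-Z-z_+$ is negligible in $L^\infty(I_+,L^2)$.

\smallskip
\textit{Step 3: from $t=0$ back to $t=-2\tau$.} We use lemma \ref{stab} three times. Each time, the $L^2L^\infty$ hypothesis follows from lemma \ref{small}(b) and proposition \ref{kick}(a).

On $[t_+,0)$, consider $B_\tau+Z_\tau$ in the frame of $B_\tau$. By step 2, $\omega$ is uniformly negligible. Moreover $Z_\tau(0)$ vanishes in a fixed neighbourhood of $S$, so lemma \ref{small}(d) and \eqref{zk} give $\omega\le\tau^{-C_n}|t|^n$ for every $n$. Take the geometric mean of these two bounds and use $s\le\tau^{-C}/|t|$. We find $\omega\le C_n\tau^ns^{-n}$ for every $n$. By \eqref{err} and lemma \ref{stab}(b), $u_\tau$ exists on $[t_+,0)$, and $u_\tau-B_\tau-Z-z_+$ is negligible there.

On $[t_-,t_+]$, consider $\tilde u+Z$ in the same frame, with the time shifted to run over $[1,1+6/\e]$. Here $\omega=O(\e^m)$. By proposition \ref{kick}(a), $\tilde u$ is negligible outside any fixed neighbourhood of $\xi_0$, so the cross terms with $Z$ are negligible. Thus $\mathcal E=O(\e^{20m-4})$. Lemma \ref{stab}(a) and proposition \ref{kick}(b) give $\|u_\tau-\tilde u-Z\|_2\le C\e^{20m-4}$ on this interval, and
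\[
\|(u_\tau-B'-Z-z_-)(t_-)\|_2\le C\e^{20m-4}\le C\lambda_0^{10}.
\]

On $I_-$, consider $B'+Z+z_-$ in the frame of $B'$, with the time $s'=1/(|\dot\lambda'|\lambda'(t))\le C/\lambda_0$. By step 2, $\omega$ and $\mathcal E$ are negligible. Lemma \ref{stab}(a) gives $\|u_\tau-B'-Z-z_-\|_2\le C\lambda_0^7$ on $I_-$.

Altogether,
\begin{equation}\label{late}
\|u_\tau-B_\tau-Z\|_2\le C\tau^{2m-2}\ \text{ on }[t_-,0),\qquad\|u_\tau-B'-Z\|_2\le C\tau^{2m-2}\ \text{ on }I_- .
\end{equation}

\smallskip
\textit{Step 4: from $t=-2\tau$ back to $t=-1$.} Let $u'$ be the solution equal to $B'+Z$ at $t=-2\tau$. For $t\le-2\tau$, \eqref{Bp} shows that $\lambda'(t)$ and $1/s'$ are comparable to $|t|$. Hence there is $t_*<0$, independent of $\tau$, such that $B'+Z$ satisfies the hypotheses of lemma \ref{stab} on $[t_*,-2\tau]$, with $\omega+\mathcal E\le C_n|t|^n$. By \eqref{late}, part (a) of that lemma applies to both $u'$ and $u_\tau$. On $[t_*,-2\tau]$ it gives
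\begin{equation}\label{early}
\|u'-B'-Z\|_2\le C_n|t|^n,\qquad\|u_\tau-u'\|_2\le C\tau^{2m-5}.
\end{equation}

Fix $t_1$ close to $0$. Since $B'(t_1)\to B(t_1)$, both $u'(t_1)$ and $u(t_1)$ are within $C|t_1|^9$ of $(B+Z)(t_1)$ when $\tau$ is small. We may assume that lemma \ref{stab} applies to $B+Z$ on $[t_*,0)$. It yields $\limsup_{\tau\to0}\|u'(t_*)-u(t_*)\|_2\le C|t_1|^6$. Letting $t_1\to0$, we get $u'(t_*)\to u(t_*)$ in $L^2$.

It follows that $u'$ and $u_\tau$ extend back to $t=-1$, and that $u'\to u$ in $L^2$ locally uniformly on $[-1,0)$. The second bound in \eqref{early} then holds on all of $[-1,-2\tau]$.

\smallskip
\textit{Step 5: conclusion.} The computation in the proof of lemma \ref{bw}, made at time $-2\tau$, bounds $\|u'(-1)\|_{\Sigma^1}$ and $\sup_{[-1,-2\tau]}\|xu'\|_2$ uniformly in $\tau$. By \eqref{theta} and \eqref{Zt}, $\|u_\tau(-1)\|_{\Sigma^1}$ and $\sup_t\|xu_\tau\|_2$ are $O(\tau^{-2m-3})$. Interpolation gives $u'(-1)\to u(-1)$ in $\Sigma^\sigma$, and
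\[
\|(u_\tau-u')(-1)\|_{\Sigma^\sigma}+\sup_{[-1,-2\tau]}\|\langle x\rangle^\sigma(u_\tau-u')\|_2\le C\tau^{(2m-5)(1-\sigma)-(2m+3)\sigma}.
\]
The exponent is positive by the choice of $m$. This proves (a).

For (b), note that $u'-u\to0$ in $L^2(\Omega)$ uniformly on $[-1,-2\tau]$. Indeed, the convergence is locally uniform, and near $t=0$ both functions are within $C|t|$ of $Z$ in $L^2(\Omega)$. On $[-2\tau,0)$ we have $\|u-Z\|_{L^2(\Omega)}\le C\tau$ and, by \eqref{late}, $\|u_\tau-Z\|_{L^2(\Omega)}\le C\tau^{2m-2}$. Interpolating each of these with the variance bounds proves (b).

Finally, a bubble with parameters $(\lambda,X)$ differs in $L^2$ from some $e^{i\gamma}Q_{\lambda,X}$ by $O(\lambda|\dot X|+\lambda|\dot\lambda|)$. This is $O(\lambda_0/\tau)$ for $B_\tau$ on $[t_-,0)$, and $O(|t|)$ for $B'$ on $[t_*,t_-]$. Also $\|Z(t)-Z(0)\|_2\le C|t|$. So (c) follows from \eqref{Bp}, \eqref{late} and \eqref{early}.
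\end{proof}

\noindent\textbf{\textit{Proof of theorem \ref{main}.}}
By remark \ref{red}, it suffices to treat (NLS). Choose $0=r_0<r_1<\cdots\to\infty$ such that the diameter of $c([r_k,r_{k+1}])$ tends to $0$. Choose points $\xi_k$ with $|\xi_k-c(r_k)|\le2^{-k}$ and $\xi_{k+1}\ne\xi_k$, and exponents $\sigma_k\uparrow1/2$. Put $S_k=[\xi_k,\xi_{k+1}]$ and $\delta_k=2^{-k-1}\delta$.

We construct solutions $u_k=u[B_k,Z_k]$ on $[-1,0)$, with blow-up point $\xi_k$ and scale $\ell_k|t|$, together with times $-1<t_0<t_1<\cdots\to0$. Start with $Z_0=0$ and the bubble $u_0=B_0$ with parameters $(|t|,\xi_0)$.

Given $u_k$, apply lemma \ref{clear} twice: to the line containing $S_k$, and to its perpendicular at $\xi_k$. Then apply proposition \ref{move} with $\sigma=\sigma_k$. Choose first $t_k\ge-2^{-k}$, later than the previous times, by part (c), and then choose $\tau$ small. We obtain $u_{k+1}$ such that each of the quantities
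\begin{gather*}
\ell_{k+1},\qquad\|Z_{k+1}(0)-Z_k(0)\|_2,\qquad\|(u_{k+1}-u_k)(-1)\|_{\Sigma^{\sigma_k}},\\
\sup_{[-1,t_k]}\|u_{k+1}-u_k\|_2,\qquad\sup_{[-1,0)}\|\langle x\rangle^{\sigma_k}(u_{k+1}-u_k)\|_{L^2(\dist(x,S_k)\ge1)}
\end{gather*}
is at most $\delta_k$. The fourth bound comes from the continuity of the flow on $[-1,t_k]$. Moreover, for each $t\in[t_k,0)$ there are $\gamma$, $\lambda$, $\xi$ with
\begin{equation}\label{stepk}
\|u_{k+1}(t)-Z_k(0)-e^{i\gamma}Q_{\lambda,\xi}\|_2\le\delta_k,\qquad\lambda\le2\ell_k|t|,\qquad\dist(\xi,S_k)\le\delta_k.
\end{equation}

The sequence $u_k$ converges in $L^2$, locally uniformly on $[-1,0)$, to a continuous function $u$. The maximal solution with datum $u(-1)$ agrees with $u$ as long as both are defined. It cannot stop before $t=0$, because it would have a strong limit at its final time. So $u$ is a solution on $[-1,0)$, and property 1 holds.

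The sequence $Z_k(0)$ converges in $L^2$ to some $u^*$. For $t\in[t_k,t_{k+1})$, define $\gamma(t)$, $\lambda(t)$ and $X(t)=\xi$ by \eqref{stepk}. On this interval $\|u-u_{k+1}\|_2\le\delta_k$, so \eqref{dec} holds with $V^*=u^*$. In particular $u(t)$ has no strong limit as $t\to0$, and $u$ blows up at that time. Any increasing homeomorphism with $\phi(t_k)=r_k$ for $k\ge1$ satisfies $X(t)-c(\phi(t))\to0$.

If $c$ is bounded, all the segments $S_k$ lie in a fixed disc. Property 3 follows by summing the weighted bounds outside a larger disc and using conservation of mass inside it. \qed

\section{Some special cases}
\noindent\textbf{\textit{Proof of theorem \ref{sets}.}}
Let $V$ be given by theorem \ref{main}. By \eqref{dec}, $V(t)\rightharpoonup V^*$ weakly in $L^2$. The convergence is strong near a point $\xi$ if and only if $\xi$ is not a limit point of $X(t)$. So the singular set is the set of limit points in $\R^2$ of $c(r)$ as $r\to\infty$.

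It remains to find a curve whose limit set in the sphere is $K$. Let $U_k$ be the open $1/k$-neighbourhood of $K$ in the sphere, with the point $\infty$ removed. This set is open and connected, and hence path connected. On $[k-1,k]$, let $c$ run inside $U_k$ through a finite $1/k$-dense subset of $U_k$, and let it end in $U_{k+1}$. The limit set of this curve is $K$. \qed

\begin{nota}
If $K\subset\R^2$, the limit points of the measures $|V(t)|^2dx$ are exactly
\[
|V^*|^2dx+\|\QQ\|_2^2\,\delta_\xi,\qquad\xi\in K.
\]
So both assertions in \eqref{MR} fail as soon as $K$ has more than one point. If $K=\{\infty\}$, then $V(t)\to V^*$ in $L^2_{loc}(\R^2)$ and $\|V^*\|_2^2=\|V(-1)\|_2^2-\|\QQ\|_2^2$. The mass of one ground-state has then escaped to infinity in finite time.
\end{nota}

The next result shows in what sense the exponent $1/2$ is optimal.

\begin{prop}\label{sharp}
Let $V$ be a solution of (M-NLS) on $[-1,0)$ that satisfies \eqref{dec}. Suppose that $V(-1)\in H^{1/2}$ and that $\sup_t\||x|^\sigma V(t)\|_2<\infty$ for some $\sigma>1/2$. Then $X(t)$ converges as $t\to0$.
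\end{prop}
\begin{proof}
We have $V\in C([-1,0),H^{1/2})$. By approximation with smooth solutions, the momentum is conserved, and
\[
\frac d{dt}\int\psi|V|^2=2\sum_i\im\int\bar v_i\nabla\psi\cdot\nabla v_i,\qquad\psi\in C_c^\infty,
\]
where the integrals on the right are pairings of $H^{1/2}$ with $H^{-1/2}$. Take $\psi=x_j\varphi(x/R)$, with $\varphi=1$ near $0$, and let $R\to\infty$. This shows that $\int x|V(t)|^2$ is affine in $t$, so it has a limit at $t=0$.

By the moment bound, $X(t)$ stays bounded as $t\to0$, and $\int_{|x|>R}|x||V(t)|^2\to0$ as $R\to\infty$, uniformly in $t$. Hence \eqref{dec} gives
\[
\int x|V(t)|^2=\int x|V^*|^2+\|\QQ\|_2^2X(t)+o(1),
\]
and $X(t)$ converges.
\end{proof}

\section{Application to global solutions of (M-NLS)}
Soliton resolution predicts that a global solution behaves like a free wave except along finitely many velocities. Hassell, Jia and Wu \cite{HJW} formulate a weak version of this kind for data of finite energy. For the data considered here, even that version fails.

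\begin{teo}
Assume (P1). Let $c:[0,\infty)\to\R^2$ be continuous and let $\delta>0$. There is a solution $U$ of (M-NLS) on $[1,\infty)$, with $U(1)\in\Sigma^\sigma$ for all $\sigma<1/2$ and $\|U(1)\|_2\le\|\QQ\|_2+\delta$, such that
\[
U(t)=e^{it\Delta}U_++e^{i\vartheta(t)}e^{i\nu(t)\cdot x/2}\,\QQ_{\mu(t),\,t\nu(t)}+o_{L^2}(1)\qquad\text{as }t\to\infty.
\]
Here $U_+\in L^2$, $\mu(t)\to0$, and $\nu(t)-c(\psi(t))\to0$ for an increasing homeomorphism $\psi:[1,\infty)\to[0,\infty)$. In particular, the velocity $\nu(t)$ may tend to infinity, or accumulate at every point of $\R^2$.
\end{teo}
\begin{proof}
Let $V$ be given by theorem \ref{main}, and set
\[
U(t,x)=t^{-1}e^{i|x|^2/4t}\,V(-1/t,x/t).
\]
This is a solution with the same mass. Multiplication by $e^{i|x|^2/4}$ is bounded on $\Sigma^0$ and on $\Sigma^1$, and hence on $\Sigma^\sigma$. So $U(1)\in\Sigma^\sigma$.

By the asymptotic formula for the free group, $t^{-1}e^{i|x|^2/4t}V^*(x/t)=e^{it\Delta}U_++o_{L^2}(1)$ for some $U_+\in L^2$. The core in \eqref{dec} becomes $e^{i\gamma}e^{i|x|^2/4t}\QQ_{\mu,t\nu}$, with $\mu(t)=t\lambda(-1/t)\to0$ and $\nu(t)=X(-1/t)$. Finally,
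\[
\frac{|x|^2}{4t}=\frac{|x-t\nu|^2}{4t}+\frac{\nu\cdot x}2-\frac{t|\nu|^2}4,
\]
and dropping the first term on the right changes the core by $O(\mu^2/t)$ in $L^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bo} J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity, Int. Math. Res. Not. (1998), 253--283.
\bibitem{BW} J. Bourgain, W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, Ann. Scuola Norm. Sup. Pisa 25 (1997), 197--215.
\bibitem{CDS} R. Carles, E. Dumas, C. Sparber, Multiphase weakly nonlinear geometric optics for Schr\"odinger equations, SIAM J. Math. Anal. 42 (2010), 489--518.
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CW} T. Cazenave, F. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, Nonlinear Anal. 14 (1990), 807--836.
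\bibitem{CR} J. Colliander, P. Rapha\"el, Rough blowup solutions to the $L^2$ critical NLS, Math. Ann. 345 (2009), 307--366.
\bibitem{Cor} S. Correia, Characterization of ground-states for a system of $M$ coupled semilinear Schr\"odinger equations and applications, J. Differential Equations 260 (2016).
\bibitem{Do} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015), 1589--1618.
\bibitem{DJMR} P. Donnat, J.-L. Joly, G. M\'etivier, J. Rauch, Diffractive nonlinear geometric optics, S\'eminaire EDP, \'Ecole Polytechnique, 1995--1996.
\bibitem{Fan} C. Fan, Log-log blow up solutions blow up at exactly $m$ points, arXiv:1510.00961.
\bibitem{FM} C. Fan, D. Mendelson, Construction of $L^2$ log-log blowup solutions for the mass critical nonlinear Schr\"odinger equation, preprint, 2020.
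\bibitem{HJW} A. Hassell, Q. Jia, X. Wu, Scattering in spacetime cones for the nonlinear Schr\"odinger equation, arXiv:2610.29265.
\bibitem{Ke} S. Keraani, On the blow up phenomenon of the critical nonlinear Schr\"odinger equation, J. Funct. Anal. 235 (2006), 171--192.
\bibitem{KK} B. Kwak, S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation, arXiv:2602.21968.
\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.
\bibitem{MMSZ} Z. Ma, C. Miao, Y. Song, J. Zheng, Rough log-log blowup solutions to mass-critical NLS in higher dimensions $d\ge3$, arXiv:2609.29818.
\bibitem{MaR} Y. Martel, P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 701--737.
\bibitem{Dec} \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, arXiv:2612.14629.
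\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. 129 (1990), 223--240.
\bibitem{MR} F. Merle, P. Rapha\"el, Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation, Comm. Math. Phys. 253 (2005), 675--704.
\bibitem{RSZ} M. R\"ockner, Y. Su, D. Zhang, Multi-bubble Bourgain--Wang solutions to nonlinear Schr\"odinger equation, arXiv:2110.04107.
\bibitem{We} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985), 472--491.
\bibitem{Xia} Z. Xia, The existence of noncollision singularities in Newtonian systems, Ann. of Math. 135 (1992), 411--468.
\end{thebibliography}
\end{document}
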